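\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,centering]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\varepsilon}
\newcommand{\vphi}{\varphi}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Flatness of nodal sets on long convex domains]{Sharp flatness of nodal sets on long convex domains in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Nodal set, convex domain, log-concave weight, dimension-free estimate.}
\subjclass[2020]{35P15, 35B05, 35J25}

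\begin{abstract}
We consider Neumann eigenfunctions for a log-concave weight on a convex domain of $\R^n$ contained in a tube of width $w$. We prove that, if the eigenvalue $\mu$ is below $c/w^2$, the nodal set lies in well separated slabs of thickness $Cw^2\sqrt\mu$, orthogonal to the tube. The constants are universal and the power of $w$ is sharp. This extends to every dimension the quadratic estimate for the width of the first Neumann nodal line. It also gives a higher-dimensional version of the theorem of Grieser and Jerison on the asymptotic flatness of the first Dirichlet nodal line. For constant weight we moreover locate the first Neumann nodal set: on a domain of unit length, it lies within $C(n)w^2$ of the zero of a Sturm--Liouville eigenfunction. This replaces the bound of order $w$, due to Jerison and to Choi, Jerison and Kim, by the optimal one.
\end{abstract}

\maketitle

\section{Introduction}

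Let $\Om\subset\R^n$, $n\ge2$, be an open bounded convex set, and let $\rho$ be a positive log-concave function on $\Om$. We write points as $z=(x,y)\in\R\times\R^{n-1}$, and we set
\[
w:=\sup\{|y-y'|\ :\ (x,y),\,(x',y')\in\Om\}.
\]
Let $H^1(\Om,\rho)$ be the closure of the Lipschitz functions in the weighted Sobolev norm. A Neumann eigenfunction with eigenvalue $\mu>0$ is a function $f\in H^1(\Om,\rho)\setminus\{0\}$ such that
\begin{equation}\label{f:eigen}
\int_\Om\rho\,\nabla f\cdot\nabla\psi=\mu\int_\Om\rho\,f\psi\qquad\forall\psi\in H^1(\Om,\rho).
\end{equation}
It is Lipschitz continuous on $\overline\Om$, and its nodal set is $\mathcal N(f):=\{z\in\overline\Om:f(z)=0\}$. The choice $\rho\equiv1$ gives the Neumann Laplacian. The Dirichlet problem is included as well: if $u_k$ are the Dirichlet eigenfunctions, $u_k/u_1$ solves \eqref{f:eigen} with the weight $u_1^2$, which is log-concave by \cite{BL}.

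When $\Om$ is long in the direction $x$, the first nodal set is expected to be close to a cross section. For planar Dirichlet eigenfunctions, Jerison proved in 1995 that the first nodal line has diameter comparable to the inradius \cite{J95}. Grieser and Jerison \cite{GJ} then showed that it is asymptotically flat: if the axes are chosen so that $w$ is minimal, and $D$ is the diameter of $\Om$, its projection onto the $x$-axis has length at most $Cw^2/D$. In higher dimensions, Jerison \cite{J95b} proved that the first nodal set of a long thin convex domain reaches the boundary. More precise information is available for special families, such as shrinking tubes with a fixed cross section \cite{FK}.

For the Neumann Laplacian, assume that $\Om$ has unit length. Jerison \cite{J00} for $n=2$, and Choi, Jerison and Kim \cite{CJK} for $n\geq3$, proved that the first nodal set lies within distance $O(w)$ of the zero of a one-dimensional eigenfunction. Zheng \cite{Zh} gave a simpler proof, and showed that for $n=2$ the nodal line has width $O(w^2)$, in analogy with \cite{GJ}. To our knowledge, for $n\ge3$ it has remained open, under either boundary condition, whether the first nodal set of a general long convex domain flattens, that is, whether its width is $o(w)$.

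The purpose of this paper is to answer this question, and to determine the exact accuracy of the one-dimensional model in the Neumann case. This is done in Theorems \ref{t:flat} and \ref{t:location} respectively. The first one covers all the eigenfunctions up to a fixed fraction of the transversal frequency $1/w$.

\begin{theorem}\label{t:flat}
There exist universal constants $c,C>0$ with the following property. Let $n\ge2$, let $\Om\subset\R^n$ be open, bounded and convex, let $\rho$ be positive and log-concave, and let $f$ be an eigenfunction whose eigenvalue satisfies $0<\mu\le c/w^2$. Then there are points $x_1<\dots<x_k$, with $x_{j+1}-x_j\ge c/\sqrt\mu$, such that
\begin{equation}\label{f:flat}
\mathcal N(f)\subset\bigcup_{j=1}^k\big\{|x-x_j|\le C\,w^2\sqrt\mu\,\big\},
\end{equation}
and $f$ has constant and opposite signs on the two faces of each of these slabs. If $\mu$ is the first positive eigenvalue, then $k=1$.
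\end{theorem}

\begin{corollary}\label{c:dirichlet}
Let $\Om$ be as above, and let $\lambda_1<\lambda_2\le\dots$ and $u_1,u_2,\dots$ be the Dirichlet eigenvalues and eigenfunctions of $-\Delta+V$ on $\Om$, with $V$ bounded and convex. The following holds with universal constants $c,C>0$.
\begin{itemize}
\item[(i)] If $i\geq2$ and $\lambda_i-\lambda_1\le c/w^2$, the nodal set of $u_i$ in $\Om$ satisfies the conclusions of Theorem \ref{t:flat} with $\mu=\lambda_i-\lambda_1$.
\item[(ii)] If $V=0$ and $w^3\lambda_1\le cD$, the nodal set of $u_2$ in $\Om$ lies in a single slab, orthogonal to the $x$-axis, of thickness at most
\[
C\,w\,\Big(\frac{w^3\lambda_1}{D}\Big)^{1/3}.
\]
\end{itemize}
\end{corollary}

Both statements are proved in Section \ref{sec:proof1}. The difficulty is that the sections of $\Om$ change shape along the axis and may be arbitrarily eccentric, while the weight may be extremely small on a part of each section. An estimate for the nodal set must hold pointwise also there. We therefore do not expand $f$ in transversal modes. Our main tool is Proposition \ref{p:comparison}, which states that $f$ obeys the comparison principle of an ordinary differential equation, up to an error quadratic in $w$. It is obtained in Section \ref{sec:comparison} by regularizing functions of $x$ with the heat flow, a device borrowed from the study of almost splitting under Ricci curvature bounds (see \cite{CC,CN}). The two ends of $\Om$, where this principle is not available, are treated separately in Section \ref{sec:ends}.

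Some comments on these results are in order.

\begin{remark}[sharpness]\label{r:sharp}
For small $\e$, the first Neumann eigenfunction of the sector $\{0<r<1,\ |\theta|<\e/2\}$ is $J_0(j_{1,1}r)$. Its nodal line is an arc of radius $r_0=j_{0,1}/j_{1,1}$, whose width is $r_0(1-\cos\frac\e2)\sim r_0w^2/8$. Hence the power $w^2$ in \eqref{f:flat} cannot be improved. Products with very small cubes show the same in every dimension. The range of $\mu$ is also optimal up to the value of $c$: on the rectangle $(0,1)\times(0,w)$, the eigenfunction $\cos(\pi y/w)$ has $\mu=\pi^2/w^2$ and vanishes somewhere on every section.
\end{remark}

\begin{remark}[on the Dirichlet rate]
If the inradius of $\Om$ is at least $aw$, then $\lambda_1\le C(n,a)/w^2$, and Corollary \ref{c:dirichlet} gives thickness $C(n,a)\,w\,(w/D)^{1/3}$. For $n=2$ this is weaker than the bound in \cite{GJ}. For $n\geq 3$, we do not know whether the exponent $1/3$ is optimal.
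\end{remark}

\begin{remark}[on the constants]
The constants in Theorem \ref{t:flat} do not depend on the dimension, on the weight, or on the shape of the sections. No regularity of $\partial\Om$ is required.
\end{remark}

We next ask where the slab lies. Let $\rho\equiv1$, assume that the projection of $\Om$ onto the $x$-axis is $(0,1)$, and let $h(x)$ be the $(n-1)$-dimensional measure of the section at $x$, divided by $|\Om|$. The model used in \cite{J00,CJK} is the first nontrivial eigenpair of
\begin{equation}\label{f:ode}
-(h\phi')'=\overline\mu\,h\phi\quad\text{in }(0,1),\qquad (h\phi')(0)=(h\phi')(1)=0.
\end{equation}
The function $\phi$ has exactly one zero, which we denote by $\overline x$.

\begin{theorem}\label{t:location}
For every $n\ge2$ there exists $C(n)>0$ such that, if $\Om\subset\R^n$ is an open bounded convex set whose projection onto the $x$-axis is $(0,1)$, every first nontrivial eigenfunction $f$ of the Neumann Laplacian on $\Om$ satisfies
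\[
\mathcal N(f)\subset\{|x-\overline x|\le C(n)\,w^2\}.
\]
\end{theorem}

By Remark \ref{r:sharp} the exponent is optimal. The proof, given in Section \ref{sec:proof2}, combines the quantitative form of Theorem \ref{t:flat} with an approximate differential equation for the averages of $f$ over the sections.

\section{Log-concave weights and the ends of the domain}\label{sec:ends}

\subsection{Notation and known results}
We normalize $\rho$ so that $\gamma:=\rho\,dz$ is a probability measure. Let $L=\Delta+\nabla\log\rho\cdot\nabla$ be the generator of the form $\int|\nabla g|^2d\gamma$ on $H^1(\Om,\rho)$, and let $P_t=e^{tL}$. The space $(\overline\Om,|\cdot|,\gamma)$ is an $\mathrm{RCD}(0,\infty)$ space. Hence the following Bakry--\'Emery estimates and Wang's Harnack inequality hold (see \cite{BGL,Wang}, and \cite{AGS,Li} for the nonsmooth setting). For bounded $g$, $t>0$ and $z,z'\in\overline\Om$,
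\begin{gather}
\Lip(P_tg)\le\Lip(g),\qquad P_t(g^2)-(P_tg)^2\le2t\Lip(g)^2,\label{f:lip}\\
\Lip(P_tg)\le(2t)^{-1/2}\|g\|_\infty,\label{f:smooth}\\
\big(P_tg(z')\big)^2\le e^{|z-z'|^2/(2t)}\,P_t(g^2)(z).\label{f:harnack}
\end{gather}
Integrating \eqref{f:harnack} in $z$, we see that $P_t$ maps $L^2$ into $L^\infty$. Thus eigenfunctions are bounded, and by \eqref{f:smooth} they are Lipschitz.

We also use the following inequality, which comes from the localization method of Payne--Weinberger \cite{PW} and Kannan--Lov\'asz--Simonovits \cite{KLS} (see also \cite{Bob}). There is a universal $C_0\geq 1$ such that, for every log-concave probability measure $\gamma'$ on $\R^n$, every $z_0\in\R^n$ and every Lipschitz $g$,
\begin{equation}\label{f:kls}
\operatorname{Var}_{\gamma'}(g)\le C_0\Big(\int|z-z_0|^2d\gamma'\Big)\int|\nabla g|^2d\gamma'.
\end{equation}

We denote by $\Sigma_\xi:=\overline\Om\cap\{x=\xi\}$ the sections, and by $S[\xi_1,\xi_2]:=\overline\Om\cap\{\xi_1\le x\le\xi_2\}$ the slabs. Differential inequalities in a slab are meant weakly, against nonnegative Lipschitz functions vanishing outside it, so they include the Neumann condition on $\partial\Om$. We shall often use the \emph{maximum principle}: if $g$ is Lipschitz, $Lg\ge ag$ in a slab $S$ for some constant $a\ge0$, and $g\le0$ on the faces of $S$, then $g\le0$ in $S$. This follows by testing with $g_+1_S$. It holds as well when $S=\overline\Om\cap\{x\ge\xi\}$, with the single face $\Sigma_\xi$.

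\smallskip
\emph{From now until Section \ref{s:conclusion} included}, $f$ is an eigenfunction and we dilate $\Om$ so that $\mu=1$. We write $\e$ for the new value of $w$, which is $w\sqrt\mu$ in the original variables. The letters $c,C$ denote universal positive constants, and $\e$ is below a universal threshold, which we lower finitely many times. We set
\[
M(\xi):=\max_{\Sigma_\xi}|f|,\qquad \osc(\xi):=\max_{\Sigma_\xi}f-\min_{\Sigma_\xi}f.
\]

\subsection{The central interval}
Let $h$ be the density of $x$ under $\gamma$, which is log-concave by Pr\'ekopa's theorem. Set $H_+(\xi):=\gamma(\{x>\xi\})$ and $H_-:=1-H_+$. If $\sigma^2$ is the variance of $h$, then \eqref{f:kls} applied to $f$ gives $1\le C_0(\sigma^2+\e^2)$. A log-concave density on the line is bounded by $1/\sigma$ (see \cite[Lemma 5.5]{LV}). Therefore
\[
h\le K/4,\qquad\text{where }K:=4\sqrt{2C_0}.
\]
The ratio $h/H_+$ is continuous and nondecreasing. It is at most $K/2$ at the median, and it tends to $+\infty$ at the right end of the support. We can thus fix $a_+$ to the right of the median with $h(a_+)=KH_+(a_+)$. In the same way we fix $a_-$ to its left with $h(a_-)=KH_-(a_-)$. We set
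\[
J:=[a_-,a_+].
\]
Since $H_\pm(a_\pm)\le1/4$, the length of $J$ is at least $2/K$.

\begin{lemma}\label{l:central}
We have $|(\log h)'|\le K$ on $J$. On $\{\dist(\cdot,J)\le\frac1{4K}\}$, we have $h>0$ and $|(\log h)'|\le2K$.
\end{lemma}

\begin{proof}
By log-concavity, the one-sided derivatives of $\log h$ lie between $-h/H_+$ and $h/H_-$. Both ratios are at most $K$ on $J$, which gives the first claim. For $a_+\le\xi\le a_++\frac1{4K}$, concavity of $\log h$ gives $h(\xi)\le e^{1/4}h(a_+)$. Hence
\[
H_+(\xi)\ge\big(1-\tfrac14e^{1/4}\big)H_+(a_+)>0 .
\]
So $\xi$ is interior to the support, $h(\xi)\le2KH_+(\xi)$, and $-2K\le(\log h)'(\xi)\le K$. The left side is symmetric.
\end{proof}

\subsection{The ends}
The next result shows that $f$ is controlled outside $J$ by its values at the endpoints of $J$. We state it for the right end; the symmetric statement holds for the left one.

\begin{proposition}\label{p:ends}\
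\begin{itemize}
\item[(i)] If $\xi\ge a_+$ is interior to the support of $h$ and $f$ has no zero on $\Sigma_\xi$, then $f$ has no zero in $\overline\Om\cap\{x\ge\xi\}$.
\item[(ii)] We have $|f(x,y)|\le Ce^{(x-a_+)^2}M(a_+)$ whenever $x\ge a_+$.
\end{itemize}
\end{proposition}

\begin{proof}
Set $T:=\Om\cap\{x>a_+\}$. We first claim that every Lipschitz function $g$ vanishing outside $T$ satisfies
\begin{equation}\label{f:friedrichs}
2\int g^2d\gamma\le\int|\nabla g|^2d\gamma.
\end{equation}
Let $T':=\Om\cap\{x>a_+-1/K\}$, and let $\gamma'$ be the normalized restriction of $\gamma$ to $T'$. By Lemma \ref{l:central},
\[
\gamma(T'\setminus T)\ge(1-e^{-1})\,h(a_+)/K\ge\gamma(T)/2.
\]
Thus $\gamma'(T)\le2/3$, and Cauchy--Schwarz gives $\int g^2d\gamma'\le3\operatorname{Var}_{\gamma'}(g)$. Since $H_+(a_++r)\le e^{-Kr}H_+(a_+)$ for $r\geq0$, the second moment of $\gamma'$ about a point of $\Sigma_{a_+}$ is at most $2/K^2+\e^2$. As $3C_0(2/K^2+\e^2)\le1/2$, the claim follows from \eqref{f:kls}.

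(i) Sections are connected, so we may assume that $f>0$ on $\Sigma_\xi$. Testing \eqref{f:eigen} with $g=f_-1_{\{x>\xi\}}$ gives $\int|\nabla g|^2d\gamma=\int g^2d\gamma$, so $g=0$ by \eqref{f:friedrichs}. Then $Lf\le0$ in $\{x\geq\xi\}$, and the maximum principle yields $f\ge\min_{\Sigma_\xi}f>0$ there.

(ii) Let $m:=M(a_+)$ and $g:=(f-m)_+1_T$. Testing with $g$ gives $\int|\nabla g|^2d\gamma=\int(g^2+mg)\,d\gamma$. By \eqref{f:friedrichs}, it follows that
\[
\int g^2d\gamma\le m^2\gamma(T).
\]
Next we test with $\psi\min\{g/\eta,1\}$, where $\psi\ge0$, and let $\eta\to0^+$. This shows that $L(g+m)\ge-(g+m)$ in the whole of $\Om$. Consequently $t\mapsto e^tP_t(g+m)$ is nondecreasing, and $g+m\le e(P_1g+m)$.

Fix $z=(x,y)\in T$. The set $T\cap\{x'\le a_++1\}$ has measure at least $\gamma(T)/2$, and its points $z'$ satisfy $|z-z'|^2\le(x-a_+)^2+2$. Averaging \eqref{f:harnack} over this set, we obtain
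\[
\big(P_1g(z)\big)^2\le e^{1+(x-a_+)^2/2}\,\frac{2}{\gamma(T)}\int g^2d\gamma\le2e^{1+(x-a_+)^2/2}m^2.
\]
Since $f\le g+m$ in $T$, this bounds $f$ from above. The same argument applies to $-f$.
\end{proof}

\section{A one-dimensional comparison principle}\label{sec:comparison}

We fix the universal constants
\begin{equation}\label{f:constants}
s:=\frac1{32K},\qquad B:=\frac4s,\qquad\delta:=\frac1{200B},
\end{equation}
and we set $J_*:=\{\dist(\cdot,J)\le4s\}$. This interval contains the $4\delta$-neighbourhood of $J$.

\begin{proposition}\label{p:comparison}
Let $[\xi_1,\xi_2]\subset J_*$ have length at most $2\delta$, and assume that $|f|\le N$ in $S[\xi_1,\xi_2]$. Let $\ell=\ell(x)$ be an affine function such that $f\le\ell$ on $\Sigma_{\xi_1}\cup\Sigma_{\xi_2}$. Then, in $S[\xi_1,\xi_2]$,
\begin{equation}\label{f:comparison}
f\le\ell+8\big(N+B|\ell'|\big)\big((x-\xi_1)(\xi_2-x)+10\e^2\big).
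\end{equation}
The same statement holds for $-f$.
\end{proposition}

\begin{remark}
Take $\ell$ constant and $N=\max_{S[\xi_1,\xi_2]}|f|$. Since $8(\delta^2+10\e^2)\le1/2$, we obtain
\begin{equation}\label{f:max}
\max_{S[\xi_1,\xi_2]}|f|\le2\max\{M(\xi_1),M(\xi_2)\}.
\end{equation}
\end{remark}

A function $\vphi(x)$ cannot serve directly as a barrier: it does not satisfy the Neumann condition, and we have no pointwise control of $\partial_x\log\rho$. We replace it by
\[
\vphi^\sharp:=\frac1{\e^2}\int_0^{\e^2}P_t\vphi\,dt .
\]
This is a Lipschitz function in the domain of $L$, with $L\vphi^\sharp=\e^{-2}(P_{\e^2}\vphi-\vphi)$.

\begin{lemma}\label{l:sharp}
On $\overline\Om\cap\{x\in J_*\}$ there are functions $\alpha,\beta$, with $\frac18\le\alpha\le2$ and $|\beta|\le B$, such that every polynomial $\vphi(x)$ of degree at most two satisfies there
\[
L\vphi^\sharp=\alpha\vphi''+\beta\vphi',\qquad|\vphi^\sharp-\vphi|\le\big(B|\vphi'|+2|\vphi''|\big)\e^2.
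\]
\end{lemma}

\begin{proof}
Let $X(x,y):=x$, and set
\[
b_t:=P_tX-X,\qquad v_t:=P_t(X^2)-(P_tX)^2.
\]

\smallskip
{\bf Step 1.} We prove that
\begin{equation}\label{f:drift}
|b_t(z)|\le B\e^2\qquad\text{for }0\le t\le\e^2\text{ and }\dist(x,J)\le5s.
\end{equation}
By \eqref{f:lip}, $P_tX$ is $1$-Lipschitz. Hence, for every $z'=(x',y')\in\overline\Om$ with $x'\ge x+s$,
\[
P_tX(z')-P_tX(z)\le\sqrt{(x'-x)^2+\e^2}\le x'-x+\frac{\e^2}{2s}.
\]
In other words,
\begin{equation}\label{f:onesided}
b_t(z)\ge b_t(z')-\frac{\e^2}{2s}.
\end{equation}
It is now enough to control $b_t(z')$ on average. Let $\psi=\psi(x')$ be the tent function of height $1$ supported in $[x+s,x+3s]$. By Lemma \ref{l:central}, $h$ varies on this interval by a factor at most $e^{1/8}$. Therefore
\[
\Big|\int\psi\,b_t\,d\gamma\Big|=\Big|\int_0^t\!\!\int\nabla\psi\cdot\nabla P_rX\,d\gamma\,dr\Big|\le t\int|\psi'|\,d\gamma\le\frac{3t}s\int\psi\,d\gamma .
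\]
Integrating \eqref{f:onesided} against $\psi\,d\gamma$ gives $b_t(z)\ge-4\e^2/s$. The upper bound follows in the same way, using points with $x'\le x-s$.

\smallskip
{\bf Step 2.} By \eqref{f:lip} we have $0\le v_t\le2t$. We claim that $v_{\e^2}(z)\ge\e^2/4$ when $x\in J_*$. Choose $z'\in\Sigma_{x+\e}$, so that $|z-z'|^2\le2\e^2$. Apply \eqref{f:harnack} with $t=\e^2$ to $g=X-P_{\e^2}X(z)$. Together with \eqref{f:drift}, this gives
\[
e\,v_{\e^2}(z)\ge\big(P_{\e^2}X(z')-P_{\e^2}X(z)\big)^2\ge(\e-2B\e^2)^2,
\]
and the claim follows for small $\e$.

\smallskip
{\bf Step 3.} Since $\vphi$ has degree at most two, Taylor's formula is exact and gives
\[
P_t\vphi-\vphi=b_t\,\vphi'+\tfrac12(v_t+b_t^2)\,\vphi''.
\]
By Steps 1 and 2, the lemma holds with $\alpha:=(v_{\e^2}+b_{\e^2}^2)/(2\e^2)$ and $\beta:=b_{\e^2}/\e^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:comparison}]
Set $A:=8(N+B|\ell'|)$ and $\vphi:=\ell+A(x-\xi_1)(\xi_2-x)$. On $[\xi_1,\xi_2]$ we have
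\[
\vphi''=-2A,\qquad B|\vphi'|\le B|\ell'|+A/8\le A/4.
\]
By Lemma \ref{l:sharp}, it follows that in the slab
\[
L\vphi^\sharp\le B|\ell'|-A/8=-N\le Lf,\qquad|\vphi^\sharp-\vphi|\le5A\e^2.
\]
On the faces we have $f\le\vphi^\sharp+5A\e^2$. By the maximum principle, this holds in the whole slab. Hence $f\le\vphi+10A\e^2$, which is \eqref{f:comparison}.
\end{proof}

\section{Proof of Theorem \ref{t:flat}}\label{sec:proof1}

The proof has three parts. In Section \ref{s:osc} we show that the oscillation of $f$ on a section is of order $\e^2$, relative to the size of $f$ nearby. In Section \ref{s:doubling} we control this size by the values of $f$ on two sections. In Section \ref{s:conclusion} we deduce that $f$ grows linearly away from each of its zeros. Corollary \ref{c:dirichlet} is then proved in Section \ref{s:dirichlet}.

\subsection{Oscillation on the sections}\label{s:osc}

\begin{proposition}\label{p:osc}
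If $\dist(\xi_0,J)\le2\delta$ and $|f|\le N$ in $S[\xi_0-2\delta,\xi_0+2\delta]$, then
\[
\osc(\xi_0)\le CN\e^2.
\]
\end{proposition}

The proof relies on the following decay estimate.

\begin{lemma}\label{l:decay}
Let $\kappa\ge1$, $r:=\kappa\e\le\delta$, and $[\xi-r,\xi+r]\subset J_*$. Let $g$ be a Lipschitz function such that $|g|\le m$ and $|Lg|\le G$ in $S:=S[\xi-r,\xi+r]$. Then
\[
\max_{\Sigma_\xi}g-\min_{\Sigma_\xi}g\le\frac{62\,m}{\sqrt\kappa}+2\kappa\e^2G.
\]
\end{lemma}

\begin{proof}
Let $\tau:=\kappa\e^2$, and consider
\[
R:=(1-\tau L)^{-1}(g1_S)=\int_0^\infty e^{-t}P_{\tau t}(g1_S)\,dt.
\]
We have $|R|\le m$, and $\Lip(R)\le2m/\sqrt\tau$ by \eqref{f:smooth}. So the oscillation of $R$ on $\Sigma_\xi$ is at most $2m/\sqrt\kappa$. Moreover $|(1-\tau L)(g-R)|\le\tau G$ in $S$.

For $\vphi:=(x-\xi)^2$, Lemma \ref{l:sharp} gives $L\vphi^\sharp\le5$ and $|\vphi^\sharp-\vphi|\le5\e^2$ in $S$. Hence the function
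\[
\Phi:=\tau G+\frac{2m}{r^2}\big(\vphi^\sharp+5\e^2+5\tau\big)
\]
satisfies $(1-\tau L)\Phi\ge\tau G$ in $S$, and $\Phi\ge2m\ge|g-R|$ on the faces. By the maximum principle, $|g-R|\le\Phi$ in $S$. On $\Sigma_\xi$ we have $\Phi\le\tau G+30m/\kappa$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:osc}]
Let $F(\xi):=\max_{\Sigma_\xi}f$. Take $\xi<\xi'$ in $[\xi_0-\delta,\xi_0+\delta]$ with $\xi'-\xi\le\delta$. We apply Proposition \ref{p:comparison} on $[\xi,\xi+\delta]$ and on $[\xi'-\delta,\xi']$, each time with $\ell$ interpolating $F$ at the endpoints. Since $|\ell'|\le2N/\delta$, we get
\begin{equation}\label{f:coarse}
|F(\xi')-F(\xi)|\le CN(\xi'-\xi+\e^2).
\end{equation}

Fix $\kappa:=124^2$ and $r:=\kappa\e$; we may assume that $r\le\delta/2$. Let $|\xi-\xi_0|\le\delta-r$, let $\ell$ interpolate $F$ at $\xi\pm r$, and set $\eta:=\max\{\osc(\xi-r),\osc(\xi+r)\}$. By \eqref{f:coarse}, $|\ell'|\le CN$. On the faces of $S[\xi-r,\xi+r]$ we have $\ell-\eta\le f\le\ell$. Proposition \ref{p:comparison} then gives $|f-\ell|\le\eta+CN\e^2$ in this slab. By Lemma \ref{l:sharp}, the function $g:=f-\ell^\sharp$ satisfies there
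\[
|g|\le\eta+CN\e^2,\qquad|Lg|\le CN,
\]
and $|\ell^\sharp-\ell|\le CN\e^2$. Thus Lemma \ref{l:decay} yields
\[
\osc(\xi)\le\tfrac12\max\{\osc(\xi-r),\osc(\xi+r)\}+CN\e^2.
\]
Starting from $\xi_0$, this inequality can be iterated $j:=\lfloor\delta/r\rfloor$ times. We obtain $\osc(\xi_0)\le2^{1-j}N+CN\e^2$, and $2^{-j}\le\e^2$ for small $\e$.
\end{proof}

\subsection{A doubling estimate}\label{s:doubling}
In the absence of a bound on the dimension, the size of $f$ near its nodal set need not be comparable to $\|f\|_\infty$. We thus need a local normalization. For $x_0\in J$ we set
\[
m(x_0):=\max\{M(x_0-\delta),M(x_0+\delta)\}.
\]

\begin{proposition}\label{p:doubling}
For every $x_0\in J$ we have
\begin{equation}\label{f:doubling}
|f(x,y)|\le Ce^{2(x-x_0)^2}\,m(x_0)\qquad\forall(x,y)\in\overline\Om.
\end{equation}
In particular, $m(x_0)>0$.
\end{proposition}

\begin{proof}
Define $\theta$ by $e^{-\theta\delta/2}=1/10$. Let $x_*$ maximize the upper semicontinuous function $e^{-\theta|\xi-x_0|}M(\xi)$ over $J$, and set $m_*:=M(x_*)$. By maximality and Proposition \ref{p:ends}\,(ii),
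\begin{equation}\label{f:weighted}
|f(x,y)|\le C\,m_*\,e^{\theta(|x-x_0|-|x_*-x_0|)+\dist(x,J)^2}\qquad\text{in }\overline\Om.
\end{equation}
In particular $m_*>0$, and $|f|\le Cm_*$ in $S[x_*-2\delta,x_*+2\delta]$. By Proposition \ref{p:osc}, after changing the sign of $f$ if needed, we have $f\ge m_*/2$ on $\Sigma_{x_*}$.

We claim that $|x_*-x_0|<\delta$. Suppose for instance that $x_*\ge x_0+\delta$; the other case is symmetric. By maximality, $M(\xi)\le e^{-\theta(x_*-\xi)}m_*$ on $[x_*-\delta,x_*]\subset J$. Thus $|f|\le m_*$ in the corresponding slab, and
\begin{equation}\label{f:small}
M(x_*-\delta)\le\frac{m_*}{100},\qquad M(x_*-\delta/2)\le\frac{m_*}{10}.
\end{equation}
Apply Proposition \ref{p:comparison} to $-f$ on $[x_*-\delta,x_*]$, with $\ell(x_*-\delta)=m_*/100$ and $\ell(x_*)=-m_*/2$. On the middle section we get
\[
f\ge\frac{49}{200}m_*-8\Big(1+\frac B\delta\Big)\Big(\frac{\delta^2}4+10\e^2\Big)m_*\ge\Big(\frac{49}{200}-\frac1{50}-C\e^2\Big)m_*\ge\frac{m_*}5.
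\]
This contradicts \eqref{f:small}, and the claim is proved.

By \eqref{f:max} we now have $m_*\le2m(x_0)$. Then \eqref{f:doubling} follows from \eqref{f:weighted}, because $\dist(x,J)\le|x-x_0|$ and $\theta|x-x_0|\le\theta^2/4+(x-x_0)^2$.
\end{proof}

\subsection{Growth away from a zero and conclusion}\label{s:conclusion}
Let $Z$ be the set of all $\xi\in J$ such that $f$ has a zero on $\Sigma_\xi$.

\begin{proposition}\label{p:growth}
There is a universal constant $C_1$ such that, for every $x_0\in Z$, either $f$ or $-f$ satisfies
\begin{equation}\label{f:growth}
\sgn(x-x_0)\,f(x,y)\ge\frac{m(x_0)}{2\delta}\big(|x-x_0|-C_1\e^2\big)\qquad\text{in }S[x_0-\delta,x_0+\delta].
\end{equation}
\end{proposition}

\begin{proof}
Write $m=m(x_0)$. After reflecting the $x$-axis and changing the sign of $f$ if needed, we may assume that $\max_{\Sigma_{x_0+\delta}}f=m$. By \eqref{f:max} and Propositions \ref{p:osc} and \ref{p:doubling},
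\[
M(\xi)\le2m,\qquad\osc(\xi)\le\eta:=Cm\e^2\le m\qquad\text{for }|\xi-x_0|\le\delta.
\]
We use Proposition \ref{p:comparison} twice to bound $f$ from below, with $N=2m$ and $|\ell'|\le3m/\delta$. By \eqref{f:constants}, the factor $A=8(N+B|\ell'|)$ then satisfies
\[
A\le\frac{8m}{\delta^2}(2\delta^2+3B\delta)\le\frac m{6\delta^2}.
\]

\smallskip
\emph{To the right of $x_0$.} We have $f\ge-\eta$ on $\Sigma_{x_0}$ and $f\ge m-\eta$ on $\Sigma_{x_0+\delta}$. Hence, for $x_0\le x\le x_0+\delta$,
\[
f\ge\frac m\delta(x-x_0)-\eta-A\big(\delta(x-x_0)+10\e^2\big)\ge\frac{5m}{6\delta}(x-x_0)-Cm\e^2.
\]

\smallskip
\emph{To the left of $x_0$.} Let $0<d\le\delta$ and $p:=\min_{\Sigma_{x_0-d}}f$. On $[x_0-d,x_0+\delta]$, we compare $f$ with the affine function taking the values $p$ and $m-\eta$ at the endpoints. Evaluating at a zero of $f$ on $\Sigma_{x_0}$, we get
\[
0\ge\frac{\delta p+d(m-\eta)}{d+\delta}-A(d\delta+10\e^2).
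\]
Since $d+\delta\le2\delta$, this gives $p\le-\frac{2m}{3\delta}d+Cm\e^2$. Finally, $f\le p+\eta$ on $\Sigma_{x_0-d}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:flat}]
Let $x_1<\dots<x_k$ be a maximal family of points of $Z$ at mutual distance at least $\delta$. Every point of $Z$ is within $\delta$ of some $x_j$. By \eqref{f:growth}, it is then within $C_1\e^2$ of $x_j$.

Suppose that $f$ has a zero $(x,y)$ with $x>a_+$. By Proposition \ref{p:ends}\,(i), $a_+\in Z$. By \eqref{f:growth}, $f$ has no zero on $\Sigma_\xi$ for $a_++C_1\e^2<\xi\le a_++\delta$. Using Proposition \ref{p:ends}\,(i) again, we find $x\le a_++C_1\e^2$. The left end is symmetric. Therefore
\[
\mathcal N(f)\subset\bigcup_{j=1}^k\{|x-x_j|\le2C_1\e^2\},
\]
and $k\ge1$ since $f$ has mean zero. By \eqref{f:growth}, $f$ has constant and opposite signs on the two faces of each slab. Undoing the dilation turns $\e^2$ into $w^2\sqrt\mu$, and $\delta$ into $\delta/\sqrt\mu$.

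If $k\ge2$, the signs of $f$ on the successive faces change at least twice, so $f$ has at least three nodal domains. For the first positive eigenvalue this is excluded by Courant's theorem, which applies because $\nabla\log\rho$ is locally bounded in $\Om$.
\end{proof}

\begin{remark}\label{r:global}
Let $f$ be a first eigenfunction, and let $x_0\in Z$. With the sign chosen as in \eqref{f:growth}, we have $f>0$, and hence $Lf\le0$, in $\{x\ge x_0+\delta\}$. Symmetrically, $f<0$ in $\{x\le x_0-\delta\}$. By the maximum principle and \eqref{f:doubling},
\[
\sgn(x-x_0)\,f\ge\frac{m(x_0)}{2\delta}\big(\min\{|x-x_0|,\delta\}-C_1\e^2\big)\ \text{ in }\overline\Om,\qquad m(x_0)\ge ce^{-2D^2}\|f\|_\infty ,
\]
where $D$ is the diameter of the dilated domain.
\end{remark}

\subsection{Proof of Corollary \ref{c:dirichlet}}\label{s:dirichlet}
(i) The ground state $u_1$ is positive, locally Lipschitz, and log-concave by \cite{BL}. The functions $gu_1$, with $g$ Lipschitz, belong to $H^1_0(\Om)$ and include $C_c^\infty(\Om)$. They satisfy
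\[
\int_\Om|\nabla(gu_1)|^2+(V-\lambda_1)(gu_1)^2=\int_\Om u_1^2|\nabla g|^2.
\]
Hence $g\mapsto gu_1$ identifies $H^1(\Om,u_1^2)$ with $H^1_0(\Om)$. The eigenpairs of \eqref{f:eigen} for $\rho=u_1^2$ are therefore $(u_i/u_1,\lambda_i-\lambda_1)$, and Theorem \ref{t:flat} applies.

\smallskip
(ii) By (i), it is enough to check that the gap $\Gamma:=\lambda_2-\lambda_1$ satisfies
\begin{equation}\label{f:gap}
\Gamma^{3/2}\le384\,\lambda_1/D.
\end{equation}
Set $t:=\Gamma/(48\lambda_1)$. We have $t\le1/2$, because $\lambda_2\le3\lambda_1$ by the Payne--P\'olya--Weinberger inequality \cite{PPW}, whose proof applies in every dimension $n\geq2$. Normalize $u_1$ in $L^2$, and extend it by zero. Let $p,q$ be the endpoints of a diameter, and for $a\in\{p,q\}$ set
\[
v_a(z):=(1-t)^{-n/2}\,u_1\Big(a+\frac{z-a}{1-t}\Big).
\]
By convexity, $v_a\in H^1_0(\Om)$. It has unit $L^2$ norm and energy $(1-t)^{-2}\lambda_1\le(1+6t)\lambda_1$. Hence
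\[
1-\langle v_a,u_1\rangle^2\le\frac{6t\lambda_1}\Gamma=\frac18.
\]
It follows that $\|v_a-u_1\|_2\le1/2$, and so $\langle v_p,v_q\rangle\ge1/2$.

On the other hand, $v_p$ and $v_q$ are translates of each other by a vector of length $tD$. By the Poincar\'e inequality for the weight $u_1^2$, the variance of $v_a^2\,dz$ in any direction is at most $1/\Gamma$. Split $\R^n$ along the hyperplane which bisects the segment joining the two barycentres. The Cauchy--Schwarz and Chebyshev inequalities give $\langle v_p,v_q\rangle\le4/(tD\sqrt\Gamma)$. Thus $tD\sqrt\Gamma\le8$, which is \eqref{f:gap}. \qed

\section{Proof of Theorem \ref{t:location}}\label{sec:proof2}

In this section $\gamma$ is the normalized Lebesgue measure on $\Om$, $\mu$ is the first positive Neumann eigenvalue, and the constants $c,C$ may depend on $n$. We may assume that $w$ is below a threshold depending on $n$, since otherwise the statement is trivial. We normalize $\|f\|_\infty=\|\phi\|_\infty=1$, and we set $d(x):=\min\{x,1-x\}$.

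\medskip
{\bf Step 1.} We collect some elementary bounds. For $z\in\overline\Om$ and $t\in(0,1)$, the set $z+t(\Om-z)$ is contained in $\Om$ and has measure $t^n$. Taking $z$ at the two ends of $\Om$, we see that the variance of $x$ is at least $c$. Together with the Payne--Weinberger inequality \cite{PW,Beb}, this gives
\[
c\le\mu\le\overline\mu\le C.
\]
By the Brunn--Minkowski inequality, $h^{1/(n-1)}$ is concave. Hence $h(\xi)\le2^{n-1}h(x)$ for $\xi\le x\le1/2$, and symmetrically on $[1/2,1]$. It follows that
\begin{equation}\label{f:tails}
\min\{H_+,H_-\}\le C\,d\,h.
\end{equation}
Since $h\phi'(x)=-\overline\mu\int_0^xh\phi=\overline\mu\int_x^1h\phi$, we obtain $|\phi'|\le Cd$. Also, $\Lip(f)\le C$ by \eqref{f:smooth}. Using small homothetic copies of $\Om$ centred at the maximum points of $|f|$ and $|\phi|$, we conclude that
\begin{equation}\label{f:mass}
\int f^2d\gamma\ge c,\qquad|h\phi'(\overline x)|=\frac{\overline\mu}2\int_0^1h|\phi|\ge c.
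\end{equation}

\medskip
{\bf Step 2.} Denote by $\langle\cdot\rangle_x$ the average over $\Sigma_x$, and set
\[
F(x):=\langle f\rangle_x,\qquad g(x):=h(x)\langle\partial_xf\rangle_x,\qquad q(x):=\langle|\nabla_yf|^2\rangle_x^{1/2}.
\]
The function $F$ is locally Lipschitz in $(0,1)$. Testing \eqref{f:eigen} with functions of $x$, and using \eqref{f:tails}, we get
\begin{equation}\label{f:flux}
g'=-\mu hF,\qquad g(0)=g(1)=0,\qquad|g|\le C\,d\,h.
\end{equation}
The Payne--Weinberger inequality on the sections gives
\begin{equation}\label{f:pw}
\langle(f-F)^2\rangle_x\le\frac{w^2}{\pi^2}\,q(x)^2.
\end{equation}
We claim that the error $E:=F'-g/h$ satisfies
\begin{equation}\label{f:error}
|E|\le3n\,\frac{w\,q}d\qquad\text{a.e. in }(0,1).
\end{equation}
(Estimates of this kind on the sections are also used by Hu \cite{Hu}, who compares the Neumann eigenvalues of thin convex domains with the one-dimensional ones up to a quadratic error.)

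Choose points $(0,y_0),(1,y_1)\in\overline\Om$, and let $\nu=(\nu_x,\nu_y)$ be the outer normal to $\Om$. By convexity, at a.e. boundary point with $0<x<1$,
\[
-Y_0\cdot\nu_y\le\nu_x\le Y_1\cdot\nu_y,\qquad\text{where }Y_0:=\frac{y-y_0}x,\quad Y_1:=\frac{y-y_1}{1-x}.
\]
Let $\psi\in C^1_c(0,1)$ and $k:=\psi\,(f-F)$. By the divergence theorem and \eqref{f:pw},
\[
\begin{aligned}
\Big|\int_\Om\partial_xk\Big|=\Big|\int_{\partial\Om}k\nu_x\Big|
&\le\Big|\int_{\partial\Om}k\,Y_0\cdot\nu_y\Big|+\int_{\partial\Om}|k|\,(Y_0+Y_1)\cdot\nu_y\\
&\le\int_\Om\frac3d\big((n-1)|k|+w|\nabla_yk|\big)\le3nw\,|\Om|\int_0^1\frac{|\psi|\,q\,h}d .
\end{aligned}
\]
Since $\int_\Om\partial_xk=-|\Om|\int_0^1\psi hE$, this proves \eqref{f:error}.

\medskip
{\bf Step 3.} Set $Q^2:=\int_0^1hq^2$. We prove that
\begin{equation}\label{f:Q}
Q\le Cw,\qquad0\le\overline\mu-\mu\le Cw^2.
\end{equation}
By \eqref{f:flux} and \eqref{f:error}, $\int_0^1|gE|\le CwQ$. Integration by parts gives $\int_0^1gF'=\mu\int_0^1hF^2$. Therefore
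\begin{equation}\label{f:energy}
\int_0^1\frac{g^2}h\ge\mu\int_0^1hF^2-CwQ.
\end{equation}
On the other hand, by Cauchy--Schwarz on the sections and \eqref{f:pw},
\[
\int_0^1\frac{g^2}h+Q^2\le\int|\nabla f|^2d\gamma=\mu\int f^2d\gamma\le\mu\int_0^1hF^2+\frac{\mu w^2}{\pi^2}Q^2.
\]
Comparing with \eqref{f:energy}, we obtain $Q\le Cw$. By \eqref{f:mass} and \eqref{f:pw}, it also follows that $\int_0^1hF^2\ge c$.

Let $\Psi$ be the primitive of $g/h$ with $\int_0^1h\Psi=0$. By \eqref{f:flux} and the variational characterization of $\overline\mu$,
\[
\int_0^1\frac{g^2}h=\mu\int_0^1hF\Psi\le\mu\Big(\int_0^1hF^2\Big)^{1/2}\Big(\frac1{\overline\mu}\int_0^1\frac{g^2}h\Big)^{1/2}.
\]
Hence $\int_0^1g^2/h\le(\mu^2/\overline\mu)\int_0^1hF^2$. Together with \eqref{f:energy}, this gives $1-\mu/\overline\mu\le Cw^2$, and \eqref{f:Q} is proved.

\medskip
{\bf Step 4.} Since $g(0)=0$ and $\phi(\overline x)=0$, we have $\int_0^{\overline x}g\phi'=\mu\int_0^{\overline x}hF\phi$. Integrating the derivative of $Fh\phi'$ over $(0,\overline x)$, and using \eqref{f:ode}, we find
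\[
F(\overline x)\,h\phi'(\overline x)=(\mu-\overline\mu)\int_0^{\overline x}hF\phi+\int_0^{\overline x}E\,h\phi'.
\]
By \eqref{f:error} and $|\phi'|\le Cd$, the last integral is at most $CwQ$ in absolute value. Then \eqref{f:Q} and \eqref{f:mass} give
\begin{equation}\label{f:Fsmall}
|F(\overline x)|\le Cw^2.
\end{equation}

Finally, we apply Remark \ref{r:global} to the dilated domain $\sqrt\mu\,\Om$. Since $c\le\mu\le C$, its diameter is at most $C$. After changing the sign of $f$ if needed, we obtain $x_0\in(0,1)$ and positive constants $c_1,c_2,C_2$, depending only on $n$, such that
\[
\sgn(x-x_0)\,f(x,y)\ge c_1\min\{|x-x_0|,c_2\}-C_2w^2\qquad\text{in }\overline\Om.
\]
For small $w$, this shows that every zero of $f$ satisfies $|x-x_0|\le Cw^2$. Averaging the same inequality over $\Sigma_{\overline x}$ and using \eqref{f:Fsmall}, we also get $|\overline x-x_0|\le Cw^2$. The theorem follows. \qed

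\begin{thebibliography}{99}

\bibitem{AGS} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Metric measure spaces with Riemannian Ricci curvature bounded from below}, Duke Math. J. 163 (2014), 1405--1490.

\bibitem{BGL} D. Bakry, I. Gentil, M. Ledoux, \emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.

\bibitem{Beb} M. Bebendorf, \emph{A note on the Poincar\'e inequality for convex domains}, Z. Anal. Anwendungen 22 (2003), 751--756.

\bibitem{Bob} S. G. Bobkov, \emph{Isoperimetric and analytic inequalities for log-concave probability measures}, Ann. Probab. 27 (1999), 1903--1921.

\bibitem{BL} H. J. Brascamp, E. H. Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. 22 (1976), 366--389.

\bibitem{CC} J. Cheeger, T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996), 189--237.

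\bibitem{CJK} S. Choi, D. Jerison, I. Kim, \emph{Locating the first nodal set in higher dimensions}, Trans. Amer. Math. Soc. 361 (2009), 5111--5137.

\bibitem{CN} T. H. Colding, A. Naber, \emph{Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of Math. 176 (2012), 1173--1229.

\bibitem{FK} P. Freitas, D. Krej\v ci\v r\'ik, \emph{Location of the nodal set for thin curved tubes}, Indiana Univ. Math. J. 57 (2008), 343--375.

\bibitem{GJ} D. Grieser, D. Jerison, \emph{Asymptotics of the first nodal line of a convex domain}, Invent. Math. 125 (1996), 197--219.

\bibitem{Hu} Q. Hu, \emph{A quadratic comparison of Neumann eigenvalues on thin convex domains in arbitrary dimension}, arXiv:2609.13710 (2026).

\bibitem{J95} D. Jerison, \emph{The diameter of the first nodal line of a convex domain}, Ann. of Math. 141 (1995), 1--33.

\bibitem{J95b} D. Jerison, \emph{The first nodal set of a convex domain}, in: Essays on Fourier analysis in honor of Elias M. Stein, Princeton Univ. Press, 1995, 225--249.

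\bibitem{J00} D. Jerison, \emph{Locating the first nodal line in the Neumann problem}, Trans. Amer. Math. Soc. 352 (2000), 2301--2317.

\bibitem{KLS} R. Kannan, L. Lov\'asz, M. Simonovits, \emph{Isoperimetric problems for convex bodies and a localization lemma}, Discrete Comput. Geom. 13 (1995), 541--559.

\bibitem{Li} H. Li, \emph{Dimension-free Harnack inequalities on $\mathrm{RCD}(K,\infty)$ spaces}, J. Theoret. Probab. 29 (2016), 1280--1297.

\bibitem{LV} L. Lov\'asz, S. Vempala, \emph{The geometry of logconcave functions and sampling algorithms}, Random Structures Algorithms 30 (2007), 307--358.

\bibitem{PPW} L. E. Payne, G. P\'olya, H. F. Weinberger, \emph{On the ratio of consecutive eigenvalues}, J. Math. and Phys. 35 (1956), 289--298.

\bibitem{PW} L. E. Payne, H. F. Weinberger, \emph{An optimal Poincar\'e inequality for convex domains}, Arch. Rational Mech. Anal. 5 (1960), 286--292.

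\bibitem{Wang} F.-Y. Wang, \emph{Logarithmic Sobolev inequalities on noncompact Riemannian manifolds}, Probab. Theory Related Fields 109 (1997), 417--424.

\bibitem{Zh} F. Zheng, \emph{Locating the first nodal set in higher dimensions}, arXiv preprint (2013).

\end{thebibliography}

\end{document}
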